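\documentclass[11pt,reqno]{article}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}

\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\med}{med}
\DeclareMathOperator{\lk}{lk}
\newcommand\MCG{\mathcal{MCG}}
\newcommand\Z{\mathbf Z}
\newcommand\R{\mathbf R}
\newcommand\C{\mathcal C}
\newcommand\M{\mathcal M}
\newcommand\Pants{\mathcal P}
\newcommand\from{\colon}
\newcommand\e{\epsilon}

\title{Counting and dimension in the rigidity of regular maps\\ between mapping class groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A map between finitely generated groups is regular if it is Lipschitz and its point preimages have bounded size. We prove that every regular map from the mapping class group of a nonexceptional surface to itself lies at bounded distance from a left multiplication. In particular these groups are coarsely co-Hopfian. A finitely generated group that admits regular maps to and from $\MCG(S)$ maps to $\MCG(S)$ by a homomorphism with finite kernel and finite index image.
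\end{abstract}

Mosher and Whyte \cite{Mos} proved that every quasi-isometry of the mapping class group of a once-punctured surface of genus at least $2$ is close to a left multiplication. Hamenst\"adt \cite{Ham} and Behrstock, Kleiner, Minsky and Mosher \cite{BKMM} extended this to all nonexceptional surfaces, and Bowditch \cite{Bow18} extended it to quasi-isometric embeddings. In this paper we remove the lower bound on distances altogether.

Write $S_g^p$ for the oriented surface of genus $g$ with $p$ punctures, and $\xi(S_g^p)=3g-3+p$ for its complexity. The group $\MCG(S)$ includes the orientation reversing classes. A map between finitely generated groups is \emph{$K$-regular} if it is $K$-Lipschitz for the word metrics and every point has at most $K$ preimages. It is \emph{regular} if this holds for some $K$.

\begin{theorem}\label{ThmMain}
Suppose that $\xi(S)\ge2$ and $1\le\xi(S')\le\xi(S)$. Then every regular map $\MCG(S)\to\MCG(S')$ is a quasi-isometry. If such a map exists and neither surface is $S_1^2$ or $S_2^0$, then $S'$ is homeomorphic to $S$ and the map is at bounded distance from a left multiplication.
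\end{theorem}

The distance is bounded in terms of $K$; this is Theorem~\ref{ThmQuant} below. As a consequence we obtain the following strengthening of \cite[Theorem 1]{Mos}.

\begin{theorem}\label{ThmGroups}
Suppose that $\xi(S)\ge2$ and $S\ne S_1^2,S_2^0$. If a finitely generated group $\Gamma$ admits regular maps $\MCG(S)\to\Gamma$ and $\Gamma\to\MCG(S)$, then there is a homomorphism $\Gamma\to\MCG(S)$ with finite kernel and finite index image.
\end{theorem}

Coarse embeddings are regular, and as far as we know both theorems are new already for coarse embeddings.

The bounds on complexity in Theorem~\ref{ThmMain} are sharp. If $\xi(S)=1$ the group is virtually free, and it has quasi-isometric self-embeddings that are not quasi-isometries. The surjection $\MCG(S_g^1)\to\MCG(S_g^0)$, $g \ge 2$, has a quasi-isometrically embedded section \cite{Mos96}, so the target cannot be allowed complexity $\xi(S)+1$. Nor is it enough for preimages to be finite: for a Dehn twist $\tau$, the map $x\mapsto\tau^{|x|}$ is Lipschitz and finite-to-one. We do not know whether preimages of uniformly subexponential growth would suffice.

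\paragraph{Contents:} The four sections treat the following topics.
\begin{enumerate}
\item Earlier results, the tools we quote, and the quantitative theorem.
\item Regular maps from a product of free groups and a free abelian group.
\item The image of a Dehn twist subgroup.
\item The induced map of curve complexes, and the end of the proof.
\end{enumerate}

\section{Survey of results and techniques}

Regular maps were introduced by Benjamini, Schramm and Tim\'ar \cite{BST}. They are closed under composition, and they include injective homomorphisms, quasi-isometric embeddings and coarse embeddings. Unlike coarse embeddings they can fold, as $n\mapsto|n|$ does on $\Z$.

\paragraph{Example: co-Hopf theorems.} Ivanov and McCarthy \cite{IM} proved that nonexceptional mapping class groups are co-Hopfian. Bowditch \cite{Bow18} proved the conclusion of Theorem~\ref{ThmMain} for quasi-isometric embeddings when $\xi(S)=\xi(S')\ge4$. A group is \emph{coarsely co-Hopfian} if all its coarse self-embeddings are coarsely onto \cite{KaL}, and Theorem~\ref{ThmMain} gives this property whenever $\xi(S)\ge2$. Gurieva \cite{Gur} recently proved a co-Hopf theorem for measurable embeddings, together with a measurable counterpart of Theorem~\ref{ThmGroups}. Her proof builds on work of Kida. Like ours, it passes from maximal families of disjoint subsurfaces to Dehn twists and then to the curve complex.

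\paragraph{Example: obstructions to coarse embeddings.} A counting argument shows that a coarse embedding of a tree is undistorted in most directions. This was exploited by Hume and Sisto \cite{HuS} and by Bensaid \cite{Ben}. Hagen and Sisto \cite{HS} showed that the same holds after projecting from the mapping class group to the pants graph, and they determined the largest product of free groups that coarsely embeds in $\MCG(S)$. Lemma~\ref{LemCount} below is a version of their estimate. They leave open whether $\MCG(S_{g-1}^3)$ embeds in $\MCG(S_g^0)$. The two complexities are equal, so Theorem~\ref{ThmMain} shows that there is not even a regular map.

\paragraph{Technique: subsurface projections.} We follow Masur and Minsky \cite{MM1,MM2}. A \emph{domain} is either a connected essential subsurface of complexity at least $1$, or an essential annulus, which we identify with its core curve. A curve \emph{cuts} a domain if it cannot be isotoped off it, and a multicurve cuts a domain if one of its curves does. A curve said to lie in a subsurface is nonperipheral there.

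Fix a complete clean marking $\mu_0$ of $S$. The orbit map $x\mapsto x\mu_0$ is a quasi-isometry from $\MCG(S)$, with its word metric $d$, to the locally finite marking graph $\M(S)$. Taking base curves gives a Lipschitz map to the pants graph $\Pants(S)$, and $\hat d$ denotes the pulled back pseudometric. For a domain $V$ we write $d_V$ and $\diam_V$ for distances and diameters of projections to the curve graph $\C(V)$. These projections are coarsely Lipschitz, uniformly in $V$. So are the projections to $\M(V)$ and $\Pants(V)$ when $V$ is nonannular. If $\xi(V)=1$ then $\C(V)=\Pants(V)$ is the Farey graph and $\M(V)$ is quasi-isometric to a locally finite tree.

\begin{fact}[Distance formulas {\cite[Theorem 6.12 and \S8]{MM2}}]\label{FactDist}
For every large enough threshold $A$, up to multiplicative and additive errors depending on $A$ and $S$, the distance $d(x,y)$ is the sum of those $d_V(x,y)$ that exceed $A$. The distance $\hat d(x,y)$ is the same sum taken over nonannular $V$. The distances between the projections to $\M(Y)$ and to $\Pants(Y)$ are given by the corresponding sums over $V\subset Y$.
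\end{fact}

\begin{fact}\label{FactB}
There is a constant $B$ with the following property. If a curve $\beta$ cuts a domain $V$, and $E\subset\MCG(S)$ satisfies $\diam_\beta(E)\ge B$, then $d_V(z,\beta)\le\diam_V(E)+B$ for all $z\in E$.
\end{fact}

When $\beta$ lies in $V$ this is the bounded geodesic image theorem \cite[Theorem 3.1]{MM2}. Otherwise it is Behrstock's inequality \cite{Beh}.

\begin{fact}\label{FactInfinite}
Every infinite set of markings has unbounded projection to some domain.
\end{fact}

This is well known; compare \cite{DHS}. Take a Hausdorff limit of distinct curves occurring in the markings. If the limit contains a minimal lamination that is not a closed curve, the projections to the support of that lamination diverge. Otherwise some leaf spirals onto a closed leaf, and the projections to that annulus diverge.

\begin{fact}[{\cite[\S5, Theorem 6.10 and \S8]{MM2}}; see also \cite{Bro}]\label{FactPath}
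The markings $x\mu_0$ and $y\mu_0$ are joined by a path of $O(d(x,y)+1)$ twist and flip moves, of which $O(\hat d(x,y)+1)$ are flips.
\end{fact}

Such a path comes from resolving a hierarchy. Steps along annular geodesics do not change the base, and the nonannular geodesics have total length $O(\hat d(x,y)+1)$.

\paragraph{Technique: asymptotic cones.} Let $Y$ be a disjoint union of nonannular domains $Y_j$, and put $\Pants(Y)=\prod\Pants(Y_j)$. The largest number of disjoint nonannular domains in $Y$ is
$$r(Y)=\sum_j\lceil\xi(Y_j)/2\rceil,$$
and this number is attained by domains of complexity one \cite{BF}.

\begin{fact}\label{FactCone}
Let $M$ be an asymptotic cone of $\Pants(Y)$.
\begin{enumerate}
\item Compact subsets of $M$ have covering dimension at most $r(Y)$ \cite{BM08}.
\item There is a symmetric map $\med\from M^3\to M$ with $\med(a,a,c)=a$ that is $\lambda$-Lipschitz in each variable, where $\lambda$ depends only on $Y$. It is the limit of the coarse median \cite{BM11,Bow20}.
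\end{enumerate}
\end{fact}

\begin{fact}[{\cite[\S4]{Bow18}}]\label{FactTrees}
Consider a product of $k$ $\R$-trees, in each of which every point has valence at least $3$. Any continuous injective map with closed image from this product to a complete median metric space of rank $k$ is a median homomorphism.
\end{fact}

The proof does not use the quasi-isometric rigidity of $\MCG(S)$. Here is the statement that we actually prove, with $L_f$ denoting left multiplication by $f$.

\begin{theorem}\label{ThmQuant}
Suppose that $\xi(S)\ge2$, that $1\le\xi(S')\le\xi(S)$, and that neither surface is $S_1^2$ or $S_2^0$. For every $K$ there is $A$ such that the following holds. If $\Phi\from\MCG(S)\to\MCG(S')$ is $K$-regular, then $S'$ is homeomorphic to $S$, and after identifying the surfaces there is $f\in\MCG(S)$ with $d_{\sup}(\Phi,L_f)\le A$.
\end{theorem}

Theorem~\ref{ThmMain} follows, because the hyperelliptic quotients give homomorphisms $\MCG(S_1^2)\to\MCG(S_0^5)$ and $\MCG(S_2^0)\to\MCG(S_0^6)$ with finite kernel and finite index image.

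\begin{proof}[Proof of Theorem~\ref{ThmGroups}]
Put $G=\MCG(S)$. Let $\Phi\from G\to\Gamma$ and $\Psi\from\Gamma\to G$ be $K$-regular, with $\Phi(1)=1$. For every $w\in\Gamma$ the map $\Psi L_w\Phi$ is $K^2$-regular, so it is within a fixed distance $A$ of a left multiplication. Hence $\Phi$ is a quasi-isometric embedding. Moreover, for all $w\in\Gamma$ and $y\in G$ there is $w'\in w\Phi(G)$ with
\begin{equation}\label{EqLift}
d(\Psi w',y)\le A,\qquad d(w,w')\le K\bigl(d(\Psi w,y)+A\bigr).
\end{equation}

Let $n$ be the largest integer such that, for every $R$, the $\Psi$-preimage of some ball of radius $A$ contains $n$ points at pairwise distances greater than $R$. It exists because these preimages have bounded size.

Suppose that $\Phi$ is not coarsely onto. Given $R$, choose $v\in\Gamma$ with $d(v,\Phi(G))>R$. Choose $w_1,\dots,w_n$ in the preimage of an $A$-ball, at pairwise distances very large compared with $R$ and $|v|$. Apply \eqref{EqLift} to each $w_i$ with $y=\Psi(w_1v)$. This gives $w_i'\in w_i\Phi(G)$ with $d(w_i,w_i')\le K(3A+K|v|)$. The $n+1$ points $w_1v,w_1',\dots,w_n'$ are then pairwise more than $R$ apart, and they lie over the $A$-ball about $y$. This contradicts the choice of $n$.

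So $\Phi$ is a quasi-isometry. The group $G$ has trivial virtual center, and it is strongly QI-rigid in the sense of \cite{Mos} by Theorem~\ref{ThmQuant}. The required homomorphism is now given by \cite[Proposition 7]{Mos}.
\end{proof}

\section{Fiber preserving regular maps}

Fix $\xi\ge2$, and put $k=\lceil\xi/2\rceil$ and $m=\xi-k\ge1$. A \emph{Farey multicurve} in a surface of complexity $\xi$ is a multicurve whose complement consists of $k$ components of complexity one, called its \emph{pieces}, and possibly some pairs of pants. It has $m$ curves. Every domain is cut by the multicurve, or is one of its curves, or is contained in a piece.

Let $F$ be the free group of rank $2$. Give $X=F^k\times\Z^m$ the sum of the standard word metrics, and write $x_i$ for the $i$th $F$-coordinate of $x\in X$. The cosets of $\Z^m$ are called \emph{fibers}. Fix $S'$ with $1\le\xi(S')\le\xi$, so that $r(S')\le k$. A constant is \emph{uniform} if it depends only on $K$ and the surfaces, and not on the map.

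\begin{theorem}\label{ThmFibers}
Let $\Psi\from X\to\MCG(S')$ be $K$-regular, and let $\sigma'$ be the set of curves $\beta$ with $\diam_\beta\Psi(\Z^m)=\infty$. Then $\xi(S')=\xi$ and $\sigma'$ is a Farey multicurve. Its pieces can be numbered $W_1',\dots,W_k'$ so that, for a uniform $A$:
\begin{itemize}
\item[(a)] $d_V(\Psi x,\sigma')\le A$ for all $x\in X$ and all domains $V$ cut by $\sigma'$;
\item[(b)] $d_V(\Psi x,\Psi y)\le A$ whenever $x_i=y_i$ and $V$ is $W_i'$ or a curve in $W_i'$.
\end{itemize}
\end{theorem}

The idea is that a random product of subtrees of $F^k$ embeds in the pants graph with sublinear error. It has top dimension there, so parallel copies of it must stay together. A fiber therefore has bounded image in the pants graph, and can only move by twisting.

\subsection{Counting}

For $z\in\MCG(S')$ and a multicurve $\nu$, possibly empty, define the \emph{twist region}
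$$Z(z,\nu,A)=\{z' : d_V(z,z')\le A\text{ for every domain }V\notin\nu\}.$$

\begin{lemma}\label{LemPack}
Suppose that a map $\{1,\dots,N\}\times\Z^n\to Z(z,\nu,A)$, with $N \ge 1$, is at most $K$-to-one and is $K$-Lipschitz on each copy of $\Z^n$. Then $n\le|\nu|$. If $n=|\nu|$ then $N$ is bounded in terms of $K$ and $A$.
\end{lemma}

\begin{proof}
Annular curve graphs are uniformly quasi-isometric to $\Z$. By Fact~\ref{FactDist}, the projections to the annuli of $\nu$ determine a point of the twist region up to an error depending on $A$. So the region contains at most $C(A)(R+1)^{|\nu|}$ points within distance $R$ of $z$. The balls of radius $R$ about the origins of the $N$ copies map into the ball of radius $KR+O(1)$ about $z$. Compare cardinalities and let $R\to\infty$.
\end{proof}

\begin{lemma}\label{LemCount}
For all $K$ and $\e>0$ there are $c,C>0$ such that for all $z\in\MCG(S')$ and $n\ge1$,
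$$\#\{z' : d(z,z')\le Kn,\ \hat d(z,z')\le cn\}\le C2^{\e n}.$$
\end{lemma}

\begin{proof}
Take $c\le1$. By Fact~\ref{FactPath}, the marking of $z'$ is reached from that of $z$ by at most $C_1n$ moves, of which at most $\ell=\lfloor C_1(cn+1)\rfloor$ are flips. Here the integer $C_1$ is independent of $c$. There are boundedly many choices for each flip, and the twists between two flips are recorded by a vector in $\Z^{\xi(S')}$. Put $N=\xi(S')(\ell+1)$. There are at most $2^N\binom{C_1n+N}{N}$ vectors in $\Z^N$ of $\ell^1$-norm at most $C_1n$. So the number of $z'$ is at most $C_2^{\ell+1}2^N\binom{C_1n+N}{N}$. The exponential growth rate of this expression in $n$ tends to $0$ with $c$.
\end{proof}

Let $T$ be the Cayley tree of $F$. Fix a subtree $U\subset T$ rooted at $1$, in which a vertex at depth $n$ has two children if $n$ is a square and one child otherwise. Write $o$ for the root of $U^k$, and put $|u|=d(o,u)$. The ball of radius $R$ about $o$ has $e^{O(\sqrt R)}$ vertices. Any asymptotic cone $D$ of $U$ based at the root is a complete $\R$-tree. Every point of $D$ is the center of an infinite tripod, because the branch points of $U$ at depth about $R$ are spaced $O(\sqrt R)$ apart.

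Let $\eta$ be a nondecreasing function with $\eta(R)=o(R)$. A map $h$ defined on the vertices of $U^n$ is a \emph{$(\kappa,\eta)$-embedding} if
$$\kappa^{-1}d(u,v)-\eta(\max\{|u|,|v|\})\le d(hu,hv)\le\kappa\, d(u,v).$$
A sequence of $(\kappa,\eta)$-embeddings, rescaled by factors tending to infinity, has as its ultralimit a $\kappa$-bilipschitz embedding of $D^n$.

Now choose $\theta=(\theta_1,\dots,\theta_k)$ at random, where the $\theta_i$ are independent and Haar distributed in the group of automorphisms of $T$ fixing $1$. For $x\in X$ define
$$h_x\from U^k\to\MCG(S'),\qquad h_x(u)=\Psi\bigl(x\cdot(\theta_1u_1,\dots,\theta_ku_k,0)\bigr).$$
Thus $h_x(o)=\Psi x$.

\begin{proposition}\label{PropRandom}
There is a uniform $\kappa$ such that the probability that $h_x$ is a $(\kappa,b\sqrt{\cdot}\,)$-embedding for $\hat d$ tends to $1$ as $b\to\infty$, uniformly in $\Psi$ and $x$.
\end{proposition}

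\begin{proof}
Only the lower bound needs proof. Take $c$ and $C$ from Lemma~\ref{LemCount} with $\e=1/4k$, and let $u,v\in U^k$ be at distance $n$. After possibly exchanging $u$ and $v$, some $v_i$ is at distance $s\ge n/2k$ from the segment $[1,u_i]$. Condition on $\theta_iu_i$ and on all $\theta_j$ with $j\ne i$. Then $h_x(u)$ is determined, while $\theta_iv_i$ is uniformly distributed on at least $2\cdot3^{s-1}\ge2^s$ vertices. We have $d(h_xu,h_xv)\le Kn$, and $\Psi$ is at most $K$-to-one. Therefore
$$\operatorname{Prob}\bigl(\hat d(h_xu,h_xv)\le cn\bigr)\le KC\,2^{-n/4k}.$$
Take $\kappa\ge\max\{1,1/c\}$. A pair with $\max\{|u|,|v|\}=R$ can violate the lower bound only if $n\ge b\sqrt R$. So the probability of failure is at most
$$\sum_{R\ge1}e^{O(\sqrt R)}KC\,2^{-b\sqrt R/4k},$$
which tends to $0$ as $b\to\infty$.
\end{proof}

We say that $\theta$ is \emph{$b$-good at $x$} when $h_x$ is such an embedding. Fix a uniform $b_0$ for which this has probability at least $3/4$.

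\subsection{Top dimensional supports}

The next proposition adapts Whyte's principle that supports of top dimensional cycles separate points \cite[\S2]{Mos}. Arguments of this kind in asymptotic cones go back to Kleiner and Leeb \cite{KL}.

\begin{proposition}\label{PropPin}
Let $Y$ be a surface with $r(Y)\le n$. For all $\kappa$ and $\eta$ there is $A$ such that the following holds. If $h,h'\from U^n\to\Pants(Y)$ are $(\kappa,\eta)$-embeddings with $d_{\sup}(h,h')<\infty$, then $d(ho,h'o)\le A$.
\end{proposition}

\begin{proof}
Put $\e=1/(4n\kappa\lambda)$, with $\lambda$ as in Fact~\ref{FactCone}. Suppose that there are pairs $h_j,h_j'$ with $d(h_jo,h_j'o)\to\infty$. Let $R_j$ be the least positive integer $R$ such that $d(h_ju,h_j'u)\le\e R$ for all $|u|\le R$. It exists because $d_{\sup}(h_j,h_j')$ is finite, and $R_j\to\infty$. Rescaling by $R_j$ gives $\kappa$-bilipschitz embeddings $\phi,\psi\from D^n\to M$, where $M$ is a cone of $\Pants(Y)$. They are $\e$-close on the unit ball. By minimality of $R_j$ there is a point $u$ with $|u|\le1/2$ and $\phi u\ne\psi u$.

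Let $Q$ be a product of $n$ segments of length $1/n$ with midpoints $u_1,\dots,u_n$. It lies in the unit ball. We claim that $\phi u\in\psi(Q)$.

Since $Q$ is contractible and $M$ is path connected, there is a homotopy $H'$ from $\phi|Q$ to $\psi|Q$. Put
$$H(v,s)=\med\bigl(\phi v,\psi v,H'(v,s)\bigr).$$
This is again a homotopy from $\phi|Q$ to $\psi|Q$, and $d(H(v,s),\phi v)\le\lambda\e$. As $\lambda\e<1/(2n\kappa)$, the set $H(\partial Q\times[0,1])$ misses $\phi u$.

Suppose that $\psi(Q)$ also misses $\phi u$. Let $\Sigma$ be the $n$-sphere $\partial(Q\times[0,1])$. For a small open ball $O$ about $u$ in $Q$, the map $H$ embeds $O\times0$, and the image is disjoint from the image of the rest of $\Sigma$. Collapsing the complement of $\phi(O)$ gives a map $q$ from $H(\Sigma)$ to an $n$-sphere such that $q\circ H|\Sigma$ has degree $\pm1$. The compact set $H(Q\times[0,1])$ has dimension at most $n$, so $q$ extends over it \cite[Theorem VI.4]{HW}. Then $q\circ H|\Sigma$ extends over a ball, which is impossible. This proves the claim.

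Each $u_i$ is the center of a tripod, so the cubes $Q$ have only the point $u$ in common. Since $\psi$ is injective, the claim gives $\phi u=\psi u$, a contradiction.
\end{proof}

\subsection{Application to products of free groups}

\begin{proof}[Proof of Theorem~\ref{ThmFibers}]\quad

\paragraph{Step 1: Fibers are bounded in the pants graph.} If $x,y$ lie in one fiber, then $d_{\sup}(h_x,h_y)\le Kd(x,y)$ for every $\theta$. Some $\theta$ is $b_0$-good at both points. By Proposition~\ref{PropPin}, $\hat d(\Psi x,\Psi y)$ is uniformly bounded. So there is a uniform $A_1$ with
\begin{equation}\label{EqFiber}
\diam_V\Psi(x\Z^m)\le A_1\quad\text{for all $x$ and all nonannular $V$.}
\end{equation}

\paragraph{Step 2: Nondegeneracy.} \emph{For every $A$ there is $R=R(A,K)$ with the following property. Let $x\in X$, and let $Y\subset S'$ be a disjoint union of nonannular domains with $r(Y)<k$. Then there are a nonannular domain $V\not\subset Y$ and an element $w\in F^k$ with $|w|\le R$ and $d_V(\Psi x,\Psi(xw))>A$.}

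Otherwise there are counterexamples $\Psi_j,x^j,Y_j$ for radii $R_j\to\infty$, and we may assume that the $Y_j$ are all homeomorphic to one surface $Y$. By Fact~\ref{FactDist}, on the image under $\Psi_j$ of $\{x^jw:|w|\le R_j\}$ the pseudometric $\hat d$ is comparable to distance in $\Pants(Y_j)$, with constants independent of $j$. Choose $\theta$ that is $b_0$-good at $x^j$ and rescale by $R_j$. In the limit the unit ball of $D^k$, which contains a $k$-cube, embeds in a cone of $\Pants(Y)$. This contradicts Fact~\ref{FactCone}.

\paragraph{Step 3: The multicurve.} We claim that there is a uniform $A_2$ such that, for crossing curves $\beta,\delta$ and any $x$,
\begin{equation}\label{EqCross}
\min\{\diam_\beta\Psi(x\Z^m),\ \diam_\delta\Psi(x\Z^m)\}\le A_2.
\end{equation}
Take $R=R(2A_1+2B,K)$ from Step 2. Suppose that both diameters exceed a large enough uniform constant. Then both are at least $B$ on every fiber $xw\Z^m$ with $|w|\le R$, since these fibers are within Hausdorff distance $R$ of $x\Z^m$. By \eqref{EqFiber} and Fact~\ref{FactB}, for all such $w$,
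$$d_V(\Psi x,\Psi(xw))\le2A_1+2B$$
whenever $V$ is nonannular and cut by $\beta$ or $\delta$. The other nonannular domains lie in the complement of the subsurface filled by $\beta$ and $\delta$. The components of this complement that have positive complexity form a subsurface $Y$ with $r(Y)\le r(S')-1<k$. This contradicts Step 2, and proves \eqref{EqCross}.

Any two fibers are at finite Hausdorff distance, so each curve of $\sigma'$ has infinite diameter on the image of every fiber. By \eqref{EqCross}, $\sigma'$ is a multicurve, possibly empty. If $V$ is cut by $\sigma'$, then $\diam_V\Psi(x\Z^m)\le\max\{A_1,A_2\}$ by \eqref{EqFiber} and \eqref{EqCross}. Fact~\ref{FactB} now gives (a).

Let $Y$ be the union of the components $Y_j$ of $S'-\sigma'$ that have positive complexity. By (a) and Step 2, $r(Y)\ge k$. The set $\Psi(\Z^m)$ has bounded projection to each individual domain in $Y_j$. By Fact~\ref{FactInfinite} it has finite image in $\M(Y_j)$. Together with (a), this puts $\Psi(\Z^m)$ in a twist region for $\sigma'$, with a constant that may depend on $\Psi$. So $|\sigma'|\ge m$ by Lemma~\ref{LemPack}. Therefore
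$$k\le\sum_j\lceil\xi(Y_j)/2\rceil\le\sum_j\xi(Y_j)=\xi(S')-|\sigma'|\le\xi-m=k.$$
Equality holds throughout. Hence $\xi(S')=\xi$, every $Y_j$ has complexity one, and $\sigma'$ is a Farey multicurve. Number its pieces $W_1',\dots,W_k'$, arbitrarily for now, and abbreviate $d_{W_l'}$ to $d_l$.

\paragraph{Step 4: Matching the factors with the pieces.} By (a) and Fact~\ref{FactDist}, $\hat d$ is uniformly comparable to $\sum_ld_l$ on $\Psi(X)$. Fix $b$. Any rescaled limit of $b$-good maps $h_x$ thus gives a bilipschitz embedding $\phi\from D^k\to E_1\times\dots\times E_k$, where the $\R$-trees $E_l$ are cones of the Farey graph. By Fact~\ref{FactTrees}, $\phi$ is a median homomorphism.

Each coordinate $\phi_l$ depends on only one factor of $D^k$. Indeed, a half-space of $E_l$ pulls back to a half-space of $D^k$, and every half-space of $D^k$ comes from a single factor. Proper half-spaces coming from different factors cross, whereas half-spaces of a tree never cross. Since $\phi$ is injective, every factor is used, so $\phi$ is a product map up to a permutation.

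Arguing by contradiction with ultralimits, we obtain the following. For each $\e>0$ there is $R_0=R_0(\e,b,K)$ such that, for every $b$-good $h=h_x$ and every $R\ge R_0$, some permutation $\rho$ satisfies
\begin{equation}\label{EqSplit}
d_{\rho(i)}(hu,hv)\le\e R\quad\text{whenever $u_i=v_i$ and $|u|,|v|\le R$.}
\end{equation}
Points $u,v$ on the $i$th axis of $U^k$ agree in all other coordinates. For such points, with $|u|,|v|\le R$, it follows that
\begin{equation}\label{EqAxis}
d_{\rho(i)}(hu,hv)\ge c_1d(u,v)-k\e R-C_1\sqrt R,
\end{equation}
where $c_1>0$ is uniform and $C_1$ depends also on $b$.

Take $u=o$ and $|v|=R$, with $\e$ small and $R$ large. Then $d_l(ho,hv)$ is at least $c_1R/2$ for $l=\rho(i)$, and at most $\e R$ for all other $l$. Comparing $R$ with $R+1$ shows that $\rho$ depends only on $h$, and not on $R$ or $\e$. So by \eqref{EqAxis}, the restriction of $h$ to the $i$th axis projects to a $(\kappa',\eta')$-embedding $U\to\C(W'_{\rho(i)})$, where $\kappa'$ and $\eta'$ depend only on $b$ and $K$. By \eqref{EqSplit}, its projections to the other pieces grow sublinearly.

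It remains to see that $\rho$ is almost surely the same for all $x$ and $\theta$. Given an end $e$ of $T$, take a geodesic ray in $X$ that tends to $e$ in the $i$th factor and is constant in the others. Let $J_i(e)$ be the set of $l$ such that the image of this ray does not grow sublinearly in $\C(W_l')$. Any two such rays are at finite distance, so $J_i(e)$ is well defined.

Fix an end $e_0$ of $U$. If $\theta$ is $b$-good at $x$, then $J_i(x_i\theta_ie_0)=\{\rho(i)\}$. Almost every $\theta$ is $b$-good at $x$ for some $b$. The ends $x_i\theta_ie_0$ are independent, and their laws are visual measures, whose null sets do not depend on $x$. By independence, no value is taken with positive probability by two different functions $J_i$. There are $k$ functions and $k$ possible values, so each $J_i$ is almost everywhere constant. Renumber the pieces so that $J_i=\{i\}$ almost everywhere. Then $\rho$ is almost surely the identity, at every $x$.

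\paragraph{Step 5: Proof of (b).} Suppose that $x_i=y_i$. Choose $\theta$ that is $b_0$-good at both points, with $\rho$ the identity at both. On the $i$th axis, $h_x$ and $h_y$ are at distance at most $Kd(x,y)$. By Step 4 and Proposition~\ref{PropPin}, applied with $n=1$ and $Y=W_i'$, there is a uniform $A_3$ with $d_i(\Psi x,\Psi y)\le A_3$.

Now let $\beta$ be a curve in $W_i'$. By Step 4 there is an element $w$ of the $i$th factor, of uniformly bounded length, with $d_i(\Psi x,\Psi(xw))>2(A_3+B)$. After possibly replacing $w$ by $1$, we have $d_i(\Psi(xw),\beta)>A_3+B$. Also $d_i(\Psi(xw),\Psi(yw))\le A_3$ by the previous paragraph. Fact~\ref{FactB} then forces $d_\beta(\Psi(xw),\Psi(yw))<B$. Since $|w|$ is uniformly bounded, so is $d_\beta(\Psi x,\Psi y)$.
\end{proof}

\section{Farey multicurves and twist subgroups}

Let $\xi=\xi(S)\ge2$ and $1\le\xi(S')\le\xi$. Write $\tau_\alpha$ for the Dehn twist about $\alpha$, and $\Z^\sigma$ for the group generated by the twists about the curves of a multicurve $\sigma$. This section proves that regular maps respect twist subgroups.

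\begin{theorem}\label{ThmTwists}
For every curve $\alpha$ in $S$ and every $K$ there is $A$ with the following property. If $\Phi\from\MCG(S)\to\MCG(S')$ is $K$-regular, then $\xi(S')=\xi$, and there is a curve $\alpha'$ in $S'$ such that
$$\diam_V\Phi(\langle\tau_\alpha\rangle)\le A\quad\text{for every domain }V\ne\alpha'.$$
\end{theorem}

\subsection{Curves and Farey multicurves}

\begin{lemma}\label{LemTop}
If $\xi$ is even, every curve belongs to a Farey multicurve. If $\xi$ is odd, every curve either belongs to a Farey multicurve or lies in a piece of one, and no curve does both.
\end{lemma}

\begin{proof}
Any $k$ disjoint domains of complexity one are the pieces of a Farey multicurve, which can be chosen to contain any given curve that cuts none of them. The components of $S-\alpha$ have total complexity $\xi-1$. So if $\xi$ is even, or if $\alpha$ separates $S$ into two sides of odd complexity, then $r(S-\alpha)=k$ and $\alpha$ belongs to a Farey multicurve.

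Let $\xi$ be odd, and let $\alpha$ be of any other type. We find a domain $W$ of complexity one containing $\alpha$, such that each component of $S-W$ has odd complexity and is attached along one curve. The formula for $r$ then gives $k-1$ further domains outside $W$.

If $\alpha$ is nonseparating, take a one-holed torus. Otherwise both sides of $\alpha$ have even complexity, and we take for $W$ the union of one pair of pants adjacent to $\alpha$ from each side. If the side is a pair of pants, use it. If it is larger and has a puncture, use a pair of pants containing that puncture. If it has no puncture, then its genus $g$ is even, and we use a pair of pants cutting off subsurfaces of genus $1$ and $g-1$.

Finally, for odd $\xi$ a Farey multicurve has $k-1$ curves and $k$ pieces. Its dual graph is therefore a tree, and all its complementary components are pieces. A connected union of $l$ pieces has complexity $2l-1$. So each curve of the multicurve separates $S$ into two sides of odd complexity. A curve in a piece is either nonseparating or has two sides of even complexity.
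\end{proof}

\subsection{Proof of Theorem~\ref{ThmTwists}}

By Lemma~\ref{LemTop} there is a Farey multicurve $\sigma$, with pieces $W_i$ and curves $\alpha_i$ in $W_i$, such that either $\alpha\in\sigma$, or $\xi$ is odd and $\alpha=\alpha_1$. Choose another curve $\beta_i$ in each $W_i$. The twists $\tau_{\alpha_i}^2$ and $\tau_{\beta_i}^2$ generate a free group $F_i$ of rank $2$ that injects in $\MCG(W_i)$. So
$$H=F_1\times\dots\times F_k\times\Z^\sigma$$
is a subgroup of $\MCG(S)$ isomorphic to $X$. For each $\gamma\in\sigma$, choose a curve that crosses $\gamma$ and no other curve of the pants decomposition $\sigma\cup\{\alpha_1,\dots,\alpha_k\}$. Let $t_\gamma$ be the twist about it. Uniform constants may now depend on these choices.

For $x\in\MCG(S)$, apply Theorem~\ref{ThmFibers} to the restriction of $\Phi L_x$ to $H$. We obtain $\xi(S')=\xi$ and a Farey multicurve $\sigma'(x)$, with constants independent of $x$. By (a) and (b),
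\begin{equation}\label{EqCoset}
\Phi(x\Z^\sigma)\subset Z(\Phi x,\sigma'(x),A_4)
\end{equation}
for a uniform $A_4$. Put $\sigma'=\sigma'(1)$, with pieces $W_i'$ numbered as in Theorem~\ref{ThmFibers}.

\paragraph{Step 1: The multicurve must move.} \emph{There is a uniform $N$ such that for each $\gamma\in\sigma$ we have $\sigma'(t_\gamma^j)\ne\sigma'$ for some $1\le j\le N$.}

Write $t=t_\gamma$, and suppose that $\sigma'(t^j)=\sigma'$ for $0\le j\le N$. Let $p_i$ be the projection to $\M(W_i')$, and consider the sequences
$$c_{ij}(n)=p_i\Phi(t^j\tau_{\alpha_i}^{2n}),\qquad n\ge0.$$
Their steps are uniformly bounded. Since $t$ commutes with $\tau_{\alpha_i}$, each $c_{ij}$ is at finite distance from $c_{i0}$.

The sequence $c_{i0}$ is proper. Otherwise it would take some value infinitely often. By (a) and (b), infinitely many cosets $\tau_{\alpha_i}^{2n}\Z^\sigma$ would then map into one twist region for $\sigma'$, contrary to Lemma~\ref{LemPack}. Hence every $c_{ij}$ is proper. By (b), the numbering of the pieces for $\Phi L_{t^j}$ must therefore agree with the numbering for $\Phi$.

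The graph $\M(W_i')$ is quasi-isometric to a locally finite tree, and $c_{i0},\dots,c_{iN}$ all converge to the same end of it. So they all pass uniformly close to a single point $e_i$, chosen far out along a ray to that end. Choose $n_{ij}$ with $c_{ij}(n_{ij})$ uniformly close to $e_i$, and put
$$x_j=t^j\prod_i\tau_{\alpha_i}^{2n_{ij}}.$$
By (b), $p_i\Phi(x_j\Z^\sigma)$ is uniformly close to $e_i$ for all $i$ and $j$. By (a), all the sets $\Phi(x_j\Z^\sigma)$ thus lie in one twist region for $\sigma'$, whose constant is independent of $N$. The cosets $x_j\Z^\sigma$ are distinct, because the multicurves $x_j\sigma=t^j\sigma$ are distinct. Lemma~\ref{LemPack} now bounds $N$ uniformly.

\paragraph{Step 2: Curves of $\sigma$.} Fix $\gamma\in\sigma$, and take $j$ from Step 1. The element $t_\gamma^j$ has uniformly bounded length and commutes with $\Z^{\sigma-\gamma}$. Applying \eqref{EqCoset} with $x=1$ and with $x=t_\gamma^j$ gives
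$$\Phi(\Z^{\sigma-\gamma})\subset Z\bigl(\Phi(1),\ \sigma'\cap\sigma'(t_\gamma^j),\ A_5\bigr)$$
for a uniform $A_5$. By Lemma~\ref{LemPack} the intersection has at least $m-1$ curves. So it equals $\sigma'-\gamma'$ for some $\gamma'\in\sigma'$. The same lemma shows that $\Phi(\Z^{\sigma-\gamma})$ has unbounded projection to each curve of $\sigma'-\gamma'$. Thus $\gamma'$ is the only curve of $\sigma'$ to which this set has bounded projection.

This description shows that $\sigma'$ and $\gamma'$ do not change when $\Phi$ is replaced by $\Phi L_a$ with $a\in\Z^\sigma$. Hence
\begin{equation}\label{EqHyperplane}
\diam_{\gamma'}\Phi(a\Z^{\sigma-\gamma})\le2A_5\quad\text{for all }a\in\Z^\sigma.
\end{equation}
Suppose that distinct curves $\gamma_1,\gamma_2$ had $\gamma_1'=\gamma_2'$. Since $\Z^\sigma=\Z^{\sigma-\gamma_1}\Z^{\sigma-\gamma_2}$, the set $\Phi(\Z^\sigma)$ would have bounded projection to this curve, contrary to the definition of $\sigma'$. So $\gamma\mapsto\gamma'$ is a bijection from $\sigma$ to $\sigma'$.

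If $\alpha\in\sigma$, then $\tau_\alpha\in\Z^{\sigma-\gamma}$ for every $\gamma\ne\alpha$, and the theorem follows from \eqref{EqCoset} and \eqref{EqHyperplane}.

\paragraph{Step 3: Curves in a piece.} Now let $\xi$ be odd and $\alpha=\alpha_1$. It suffices to bound the projections of $E=\Phi(\langle\tau_\alpha^2\rangle)$. By Theorem~\ref{ThmFibers}, they are uniformly bounded in all domains cut by $\sigma'$, and in all domains contained in some $W_i'$ with $i\ne1$.

For $\gamma\in\sigma$ and $j$ as in Step 2, write $\sigma'(t_\gamma^j)=(\sigma'-\gamma')\cup\{\gamma''\}$. Since $t_\gamma^j$ commutes with $\tau_\alpha$, statement (a) for $\Phi L_{t_\gamma^j}$ uniformly bounds the projections of $E$ to all domains cut by $\gamma''$. The curve $\gamma''$ does not belong to $\sigma'$, and by Lemma~\ref{LemTop} it does not lie in a piece of $\sigma'$. So it crosses $\sigma'$, necessarily at $\gamma'$. As $\gamma$ varies, this bounds the projections of $E$ to all curves of $\sigma'$.

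Finally, choose $\gamma$ so that $\gamma'$ is a boundary curve of $W_1'$. Then $\gamma''$ cuts $W_1'$. As $W_1'$ has complexity one, $\gamma''$ also crosses every curve in $W_1'$, with at most one exception. That exception is the only domain in which we have not bounded $E$. It must exist because $E$ is infinite, and we call it $\alpha'$. \qed

\section{Combinatorial techniques: edge preserving maps of curve complexes}

In this section $\C(S)$ is the simplicial complex of multicurves. A map of vertices is \emph{edge preserving} if it takes distinct disjoint curves to distinct disjoint curves. We use the following statement, most cases of which are contained in the work of Hern\'andez Hern\'andez \cite{HH1,HH2} and Irmak \cite{Irm}.

\begin{proposition}\label{PropEdge}
If $\xi(S)=\xi(S')\ge2$, then every edge preserving map $\C(S)\to\C(S')$ is an isomorphism.
\end{proposition}

We first use it to finish the main argument, and then deduce it from the case of the five-punctured sphere.

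\subsection{Proof of Theorem~\ref{ThmQuant}}

By Theorem~\ref{ThmTwists}, $\xi(S')=\xi(S)$. The set $\Phi(\langle\tau_\alpha\rangle)$ is infinite, so by Fact~\ref{FactDist} the curve $\alpha'$ is the unique domain to which it has unbounded projection. Denote this curve by $\Phi_*(\alpha)$.

For $x\in\MCG(S)$, the coset $x\langle\tau_\alpha\rangle=\langle\tau_{x\alpha}\rangle x$ is at finite Hausdorff distance from $\langle\tau_{x\alpha}\rangle$. So $(\Phi L_x)_*(\alpha)=\Phi_*(x\alpha)$. Theorem~\ref{ThmTwists} and Fact~\ref{FactB}, applied to $\Phi L_x$, give a constant $A_\alpha$ that is independent of $x$ and $\Phi$ and satisfies
\begin{align}
\diam_V\Phi(x\langle\tau_\alpha\rangle)&\le A_\alpha&&\text{if }V\ne\Phi_*(x\alpha),\label{EqLine}\\
d_V(\Phi x,\Phi_*(x\alpha))&\le A_\alpha&&\text{if $\Phi_*(x\alpha)$ cuts $V$.}\label{EqShort}
\end{align}

Let $\alpha,\beta$ be distinct disjoint curves, and put $\alpha'=\Phi_*(\alpha)$ and $\beta'=\Phi_*(\beta)$. If $\alpha'=\beta'$, then by \eqref{EqLine} the group $\langle\tau_\alpha,\tau_\beta\rangle\cong\Z^2$ maps into a twist region for one curve, contrary to Lemma~\ref{LemPack}. If $\alpha'$ crosses $\beta'$, then \eqref{EqShort} with $x=\tau_\beta^n$ bounds the projection of $\Phi(\langle\tau_\beta\rangle)$ to $\beta'$, contrary to the definition of $\beta'$. Thus $\Phi_*$ is edge preserving, and by Proposition~\ref{PropEdge} it is an isomorphism.

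Since $S_1^2$ and $S_2^0$ are excluded, the theorems of Ivanov, Korkmaz and Luo \cite{Iva,Kor,Luo} show that $S'$ is homeomorphic to $S$. After identifying the surfaces, they also show that $\Phi_*$ is induced by some $f\in\MCG(S)$.

Let $x\in\MCG(S)$, and let $V$ be any domain. One of the finitely many curves $\alpha$ of $\mu_0$ has the property that $fx\alpha$ cuts $V$. This curve $fx\alpha=\Phi_*(x\alpha)$ belongs to the marking $fx\mu_0$. So \eqref{EqShort} bounds $d_V(\Phi x,fx)$ uniformly. By Fact~\ref{FactDist}, $d(\Phi x,fx)$ is uniformly bounded. \qed

\subsection{Proof of Proposition~\ref{PropEdge}}

An edge preserving map $\phi$ is injective on simplices, so it maps $\lk(\nu)$ to $\lk(\phi\nu)$ for every multicurve $\nu$. We show by induction on $n=\xi(S)-|\nu|\ge2$ that this map of links is an isomorphism. The proposition is the case $\nu=\emptyset$.

\paragraph{Base case: $n=2$.} Each link is either complete bipartite, or is the curve complex of a surface of complexity two. In the latter case it is isomorphic to $\C(S_0^5)$ \cite{Luo}, a graph that contains pentagons but no $4$-cycles.

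Suppose that $\lk(\nu)\cong\C(S_0^5)$. Then $\lk(\phi\nu)$ is not bipartite, so it too is isomorphic to $\C(S_0^5)$. Irmak \cite{Irm} proved that every edge preserving self-map of $\C(S_0^5)$ is induced by a homeomorphism. So the map of links is an isomorphism.

Every multicurve with $\xi(S)-1$ curves contains a multicurve $\nu$ of this kind: delete a boundary curve of its complementary component of complexity one. It follows that $\phi$ is bijective on the link of every multicurve with $\xi(S)-1$ curves.

Suppose now that $\lk(\nu)$ is complete bipartite. Each of its sides is the link of a multicurve with $\xi(S)-1$ curves, so $\phi$ is injective on each side. The image thus contains a $4$-cycle, and $\lk(\phi\nu)$ is complete bipartite. Each side maps bijectively to a side, so we again have an isomorphism.

\paragraph{Induction step: $n\ge3$.} By induction, the map $\lk(\nu)\to\lk(\phi\nu)$ is an isomorphism on the link of every vertex. Both complexes are joins of curve complexes of surfaces with total complexity $n$. The curve complex is connected in complexity at least $2$, and simply connected in complexity at least $3$ \cite{Har}. A join of two nonempty complexes is connected, and it is simply connected if one of them is connected. Hence both links are connected and simply connected. The map between them is a covering map, and therefore an isomorphism. \qed

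\begin{thebibliography}{99}

\bibitem{Beh} J.~Behrstock, \emph{Asymptotic geometry of the mapping class group and Teichm\"uller space}, Geom. Topol. 10 (2006).

\bibitem{BKMM} J.~Behrstock, B.~Kleiner, Y.~Minsky and L.~Mosher, \emph{Geometry and rigidity of mapping class groups}, Geom. Topol. 16 (2012).

\bibitem{BM08} J.~Behrstock and Y.~Minsky, \emph{Dimension and rank for mapping class groups}, Ann. of Math. 167 (2008).

\bibitem{BM11} J.~Behrstock and Y.~Minsky, \emph{Centroids and the rapid decay property in mapping class groups}, J. Lond. Math. Soc. 84 (2011).

\bibitem{BST} I.~Benjamini, O.~Schramm and \'A.~Tim\'ar, \emph{On the separation profile of infinite graphs}, Groups Geom. Dyn. 6 (2012).

\bibitem{Ben} O.~Bensaid, \emph{Coarse embeddings of symmetric spaces and Euclidean buildings}, preprint, 2022.

\bibitem{Bow18} B.~Bowditch, \emph{Large-scale rigidity properties of the mapping class groups}, Pacific J. Math. 293 (2018), 1--73.

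\bibitem{Bow20} B.~Bowditch, \emph{Large-scale rank and rigidity of the Weil--Petersson metric}, Groups Geom. Dyn. 14 (2020), 607--652.

\bibitem{Bro} J.~Brock, \emph{The Weil--Petersson metric and volumes of 3-dimensional hyperbolic convex cores}, J. Amer. Math. Soc. 16 (2003).

\bibitem{BF} J.~Brock and B.~Farb, \emph{Curvature and rank of Teichm\"uller space}, Amer. J. Math. 128 (2006).

\bibitem{DHS} M.~Durham, M.~Hagen and A.~Sisto, \emph{Boundaries and automorphisms of hierarchically hyperbolic spaces}, Geom. Topol. 21 (2017).

\bibitem{Gur} A.~Gurieva, \emph{Self measurable embeddings of mapping class groups}, arXiv:2610.12054.

\bibitem{HS} M.~Hagen and A.~Sisto, \emph{Coarse embeddings of products of trees as quasi-isometry invariants}, arXiv:2607.08356.

\bibitem{Ham} U.~Hamenst\"adt, \emph{Geometry of the mapping class groups III: Quasi-isometric rigidity}, arXiv:math/0512429.

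\bibitem{Har} J.~Harer, \emph{The virtual cohomological dimension of the mapping class group of an orientable surface}, Invent. Math. 84 (1986).

\bibitem{HH1} J.~Hern\'andez Hern\'andez, \emph{Edge-preserving maps of curve graphs}, arXiv:1611.08328.

\bibitem{HH2} J.~Hern\'andez Hern\'andez, \emph{Graph morphisms and exhaustion of curve graphs of low-genus surfaces}, arXiv:2307.15161.

\bibitem{HuS} D.~Hume and A.~Sisto, \emph{Groups with no coarse embeddings into hyperbolic groups}, New York J. Math. 23 (2017).

\bibitem{HW} W.~Hurewicz and H.~Wallman, \emph{Dimension Theory}, Princeton University Press, 1941.

\bibitem{Irm} E.~Irmak, \emph{Edge preserving maps of the curve graphs in low genus}, Topology Proc. 54 (2019); arXiv:1803.08806.

\bibitem{Iva} N.~Ivanov, \emph{Automorphisms of complexes of curves and of Teichm\"uller spaces}, Internat. Math. Res. Notices (1997).

\bibitem{IM} N.~Ivanov and J.~McCarthy, \emph{On injective homomorphisms between Teichm\"uller modular groups I}, Invent. Math. 135 (1999).

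\bibitem{KaL} I.~Kapovich and A.~Lukyanenko, \emph{Quasi-isometric co-Hopficity of non-uniform lattices in rank-one semi-simple Lie groups}, arXiv:1204.4193.

\bibitem{KL} B.~Kleiner and B.~Leeb, \emph{Rigidity of quasi-isometries for symmetric spaces and Euclidean buildings}, Publ. Math. IH\'ES 86 (1997).

\bibitem{Kor} M.~Korkmaz, \emph{Automorphisms of complexes of curves on punctured spheres and on punctured tori}, Topology Appl. 95 (1999).

\bibitem{Luo} F.~Luo, \emph{Automorphisms of the complex of curves}, Topology 39 (2000).

\bibitem{MM1} H.~Masur and Y.~Minsky, \emph{Geometry of the complex of curves I: Hyperbolicity}, Invent. Math. 138 (1999).

\bibitem{MM2} H.~Masur and Y.~Minsky, \emph{Geometry of the complex of curves II: Hierarchical structure}, Geom. Funct. Anal. 10 (2000).

\bibitem{Mos96} L.~Mosher, \emph{Hyperbolic extensions of groups}, J. Pure Appl. Algebra 110 (1996).

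\bibitem{Mos} L.~Mosher, \emph{Homology and dynamics in quasi-isometric rigidity of once-punctured mapping class groups}, arXiv:math/0308065.

\end{thebibliography}

\end{document}
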